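\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ud{\,\mathrm{d}}
\newcommand\e{\varepsilon}
\newcommand\HH{\mathcal H}
\newcommand\LL{\mathcal L}
\newcommand\NN{\mathcal N}
\newcommand\loc{\mathrm{loc}}
\newcommand\app{\mathrm{app}}
\newcommand\jp[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Failure of soliton resolution for 1D NLKG]
{Failure of soliton resolution for the one-dimensional undamped nonlinear Klein-Gordon equation}
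\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the soliton resolution conjecture is false in the energy space for
\[
\partial_t^2u-\partial_x^2u+u-|u|^{p-1}u=0\quad\mbox{on $\RR\times\RR$,}
\]
for every $p>8$. We construct global solutions, with smooth data arbitrarily close to the ground state, made of one soliton and of a remainder which tends uniformly to $0$. Most of the energy of the remainder stays at distance $O(t/\log t)$ from the soliton, so that it is carried neither by solitons nor by a free wave. The same phenomenon occurs for the stable kinks of a family of double-well potentials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
This article concerns the focusing Klein-Gordon equation
\begin{equation}\label{nlkg}
\partial_t^2u-\partial_x^2u+u-f(u)=0,\quad (t,x)\in\RR\times\RR,\quad f(u)=|u|^{p-1}u.
\end{equation}
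We write $\vec u=(u,\partial_tu)$, $\HH^k=H^k\times H^{k-1}$ and $q=\frac{p-1}2$. The energy space is $\HH^1$. The solitons of \eqref{nlkg} are the solutions $\pm\vec Q_v(x-vt-x_0)$, $|v|<1$, where
\[
Q(x)=\big((q+1)\sech^2(qx)\big)^{\frac1{2q}},\quad Q_v(x)=Q\Big(\frac x{\sqrt{1-v^2}}\Big),\quad \vec Q_v=(Q_v,-vQ_v').
\]

When a damping term $2\alpha\partial_tu$, $\alpha>0$, is added to \eqref{nlkg}, C\^ote, Martel and Yuan \cite{CMY} proved for $p>2$ that every global solution approaches $0$ or a sum of decoupled solitons in $\HH^1$. See also \cite{BRS} for the radial case in higher dimensions. These theorems are dissipative versions of the soliton resolution conjecture. For \eqref{nlkg} with $p>5$, a range in which small solutions scatter, the conjecture in the energy space predicts that every solution bounded in $\HH^1$ on $[0,\infty)$ satisfies
\begin{equation}\label{eq:SRC}
\lim_{t\to\infty}\Big\|\vec u(t)-\sum_{k=1}^K\sigma_k\vec Q_{v_k}(\cdot-z_k(t))-\vec u_L(t)\Big\|_{\HH^1}=0.
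\end{equation}
Here $K\ge0$, $\sigma_k=\pm1$, $z_{k+1}-z_k\to\infty$, and $u_L$ is a finite energy solution of the free Klein-Gordon equation. The analogous statement for the radial energy critical wave equation in dimension $3$ is a theorem \cite{DKM}.

At energies slightly above that of $Q$, the resolution \eqref{eq:SRC} was proved by Krieger, Nakanishi and Schlag \cite{KNS} for \emph{even} solutions of \eqref{nlkg} and all $p>5$. For the cubic equation in dimension $3$, Nakanishi and Schlag \cite{NS} proved the corresponding result without any symmetry. In dimension $1$, the results of \cite{KMMV,CLY} on moving kinks allow general finite energy perturbations, and give convergence locally in space.

We show that, in dimension $1$ and without symmetry, \eqref{eq:SRC} already fails for solutions which remain close to a single soliton.

\begin{theorem}\label{th:1}
Let $p>8$. There exists $C>1$ such that the following holds for all small $\delta>0$. There exist a solution $\vec u\in C([0,\infty),\HH^4)$ of \eqref{nlkg} with smooth initial data, a speed $v_\infty\in(0,\delta)$ and a $C^2$ function $z$ such that
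\[
\vec\rho(t)=\vec u(t)-\vec Q_{v_\infty}(\cdot-z(t))
\]
has the following properties.
\begin{enumerate}
\item \emph{Convergence to a soliton.}
\[
\sup_{t\ge0}\|\vec\rho(t)\|_{\HH^4}\le C\delta,\qquad \lim_{t\to\infty}\|\vec\rho(t)\|_{L^\infty\times L^\infty}=0.
\]
\item \emph{Slow acceleration.} For all large $t$,
\[
\frac1{C\log t}\le v_\infty-\dot z(t)\le\frac C{\log t}.
\]
\item \emph{Confinement.} For all large $t$, with $I_t=\{x:|x-z(t)|\le Ct/\log t\}$,
\[
\|\vec\rho(t)\|_{\HH^1(I_t)}\ge\frac\delta C,\qquad \|\vec\rho(t)\|_{\HH^1(\RR\setminus I_t)}\le\delta^2.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:1}
The solutions of Theorem~\ref{th:1} admit no decomposition \eqref{eq:SRC}.
\end{corollary}

\begin{proof}
By the $t^{-1/2}$ dispersive estimate and density, the $\HH^1$ norm of a free wave on any family of intervals of length $o(t)$ tends to $0$. Assume \eqref{eq:SRC}. Comparing with (i) on intervals of bounded length, we find $K=1$, $\sigma_1=1$, $v_1=v_\infty$ and $z_1-z\to0$. Thus $\vec\rho-\vec u_L\to0$ in $\HH^1$, which contradicts (iii).
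\end{proof}

The instability of $Q$ is not the cause of this behavior. For an integer $q\ge4$, let
\begin{equation}\label{def:H}
H(x)=\int_0^x\sech^{1/q}(qs)\ud s.
\end{equation}
As checked in Section~\ref{S:5}, there are smooth even potentials $W\ge0$, vanishing only at $\pm H(\infty)$, such that $W(H)=\frac12(H')^2$. For such $W$, the function $H$ is the energy minimizing, orbitally stable kink of
\begin{equation}\label{eq:kink}
\partial_t^2u-\partial_x^2u+W'(u)=0.
\end{equation}

\begin{theorem}\label{th:2}
Theorem~\ref{th:1} holds for \eqref{eq:kink}, with $H$ instead of $Q$ and $\HH^3$ instead of $\HH^4$. Moreover, properties \textnormal{(i)--(iii)} persist, with other $z$ and $v_\infty$, when one adds to the initial data any $\vec\varphi$ with $\|\jp x\vec\varphi\|_{\HH^3}$ small enough.
\end{theorem}

\begin{remark}
Here is an informal description of the solutions. A wave train of amplitude $|x|^{-1/2}/\log|x|$, hence of finite energy, arrives from the left. It is partially reflected by the soliton, and pushes it with a force of order $t^{-1}(\log t)^{-2}$. A wide and slow wave packet, the \emph{cloud}, is placed on the right. At low frequency, the soliton acts as an almost perfect mirror. It keeps catching up with the cloud, and the speed communicated at each reflection is much smaller than the speed $v_\infty-\dot z$ that the soliton has yet to gain. So the cloud remains between $z(t)$ and $v_\infty t$.
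\end{remark}

\begin{remark}
Non-radiating components which spread sublinearly are a well-known obstacle to proving soliton resolution for Schr\"odinger type equations; see \cite{Tao,LS}. Examples are known in the presence of time-dependent potentials \cite{SW}. Our mechanism is closest to Yafaev's counterexample to asymptotic completeness for long-range three-body quantum systems \cite{Ya}, where a slowly decaying force binds a particle in a widening state. In Theorem~\ref{th:1}, the equation is autonomous, the nonlinearity is short-range, and the force is created by the solution itself. Radiation pressure on solitons is a classical topic in physics; see \emph{e.g.}~\cite{FLR}.

A counterexample of a different nature was recently given in \cite{CHS} for the quintic wave equation in dimension $3$. There, the profile of a sign-changing soliton does not converge. In our examples, the profile and the speed both converge. Since $\vec\rho\to0$ uniformly, allowing a larger class of localized profiles would not restore \eqref{eq:SRC}.
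\end{remark}

\begin{remark}
The slow decay of the initial data is essential to the construction. We claim nothing about the conjecture for rapidly decaying data or for generic data. The condition $p>8$ comes from \eqref{eq:Gn}, and the range $5<p\le8$ is left open.
\end{remark}

The proof uses the Darboux transformation and virial method of \cite{KMM,KMMV}, the hyperboloids of \cite{Kl}, a propagation observable in the spirit of \cite{Gr}, and a topological argument for the unstable mode as in \cite{CMM,CMY}. The main new estimates are Propositions~\ref{pr:hyp} and~\ref{pr:cloud}.

\subsection{Notation and basic facts on the solitary wave}
We set $\jp y=(1+y^2)^{1/2}$ and $\Box=\partial_t^2-\partial_x^2$, and we denote by $\langle\cdot,\cdot\rangle$ the $L^2$ scalar product. We fix a smooth nondecreasing function $\Theta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. When a curve $z$ is given, we write $y=x-z(t)$, and the functions and operators below are taken in the variable $y$. For $\vec\eta=(\eta_1,\eta_2)$, let
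\[
\|\vec\eta\|_{k,\loc}^2=\int\jp y^{-4}\Big(\sum_{j\le k}|\partial_x^j\eta_1|^2+\sum_{j\le k-1}|\partial_x^j\eta_2|^2\Big)\ud x,\qquad \|\cdot\|_\loc=\|\cdot\|_{1,\loc}.
\]

The construction depends on a large integer $n_0$. For $n\ge n_0$, let
\[
T_n=e^{n^2},\qquad J_n=[T_n,T_{n+1}],
\]
\[
\|\vec\eta\|_{k,(n)}=\|\eta_1\|_{L^\infty(J_n\times\RR)}+\sup_{J_n}\|\vec\eta\|_{k,\loc}+\Big(\int_{J_n}\|\vec\eta\|_{k,\loc}^2\ud t\Big)^{\frac12}.
\]
Implicit constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\delta$, $n_0$, $n$ or $t$. From now on, $o(1)$ denotes a quantity tending to $0$ as $n_0\to\infty$, for fixed $\delta$, uniformly in $n$ and $t$.

The linearized operator is
\[
\LL=-\partial_y^2+1-f'(Q),\qquad f'(Q)=(q+1)(2q+1)\sech^2(qy).
\]
We have $\LL Q'=0$ and $\LL Y=-\nu^2Y$, where $\nu=\sqrt{q(q+2)}$ and $Y$ is the $L^2$ normalized positive multiple of $\sech^{1+1/q}(qy)$. Let $P$ be the orthogonal projection onto $\spn\{Y,Q'\}$. As in \cite{KMM}, set
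\[
S_1=\partial_y+(q+1)\tanh(qy),\quad S_2=\partial_y+\tanh(qy),\quad S=S_2S_1.
\]
One computes $S_1^*S_1=\LL+\nu^2$, $S_1S_1^*=S_2^*S_2+\nu^2$ and
\[
S_2S_2^*=\LL_0:=-\partial_y^2+1+V,\qquad V(y)=(q-1)\sech^2(qy).
\]
It follows that $S^*S=\LL(\LL+\nu^2)$ and $SS^*=\LL_0(\LL_0+\nu^2)$. With $\mathcal R=S^*(SS^*)^{-1}$, we get
\begin{equation}\label{eq:S}
S\LL=\LL_0S,\qquad S\mathcal R=1,\qquad \mathcal RS=1-P.
\end{equation}
Since $V\ge0$, the Green functions of $\LL_0$ and $\LL_0+\nu^2$ lie between $0$ and those of the same operators without $V$. Thus the kernel of $\mathcal R$ decays exponentially off the diagonal, $\mathcal R$ is bounded on $L^\infty$, and it gains two derivatives in Sobolev norms, with or without the weight $\jp y^{-2}$.

Let $\Psi$ be the solution of $\LL\Psi=2\Psi$ such that, up to exponentially small terms,
\[
\Psi(y)=e^{iy}+c_{\rm r}e^{-iy}\ \mbox{ as $y\to-\infty$,}\qquad \Psi(y)=c_{\rm t}e^{iy}\ \mbox{ as $y\to+\infty$.}
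\]
It is orthogonal to $Y$ and $Q'$. The classical formula for the $\sech^2$ potential \cite[\S25]{LaLi} reads
\[
|c_{\rm r}|^2=1-|c_{\rm t}|^2=\frac{\sin^2(\pi/q)}{\sin^2(\pi/q)+\sinh^2(\pi/q)}>0.
\]
The derivative of $|\Psi'|^2+(1+f'(Q))|\Psi|^2$ is $f''(Q)Q'|\Psi|^2$, and so
\begin{equation}\label{eq:pressure}
\int f''(Q)Q'|\Psi|^2=-4|c_{\rm r}|^2.
\end{equation}

\section{Linear waves and a moving repulsive potential}\label{S:2}
A curve $z$ is called \emph{admissible} on an interval $I$ if it is $C^1$, piecewise $C^2$, and satisfies $|\dot z|\le\frac14$ and $\int_I|\ddot z|\le1$. We study the system
\begin{equation}\label{eq:lin}
\partial_t\vec\eta=\big(\eta_2,\ \partial_x^2\eta_1-\eta_1-V(y)\eta_1+F\big)+\vec G.
\end{equation}
When $\vec G=0$, we write $\eta=\eta_1$, so that $(\Box+1+V(y))\eta=F$. A solution is \emph{homogeneous} if $F=0$ and $\vec G=0$. The computations of this Section are performed for regular solutions and extended by density.

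\subsection{Energy and local decay}
Let $X=\partial_x+\dot z\partial_t$.

\begin{lemma}\label{le:vir}
If $z$ is admissible on $[t_1,t_2]$ and $\vec G=0$, then
\begin{multline}\label{eq:vir}
\int_{t_1}^{t_2}\|\vec\eta\|_\loc^2\ud t\lesssim\|\vec\eta(t_1)\|_{\HH^1}^2+\|\vec\eta(t_2)\|_{\HH^1}^2+\int_{t_1}^{t_2}|\ddot z|\|\vec\eta\|_{\HH^1}^2\ud t\\
+\int_{t_1}^{t_2}\!\!\int|F|\big(|X\eta|+\jp y^{-2}|\eta|\big)\ud x\ud t.
\end{multline}
\end{lemma}

\begin{proof}
Let $\mu=Xy=1-\dot z^2$. We write $\simeq$ for equality up to derivatives in $t$ or $x$ of quadratic forms in $(\eta,\eta_t,\eta_x)$ with bounded coefficients, and up to $\ddot z$ times such forms. The integrals of these terms are bounded by the first three terms on the right of \eqref{eq:vir}. For functions $\Phi(y)$ and $c(y)$, bounded together with their derivatives, integration by parts gives
\begin{align}
F\,\Phi X\eta&\simeq\Phi'(X\eta)^2-\tfrac\mu2\Phi'\big(\eta_x^2-\eta_t^2+(1+V)\eta^2\big)-\tfrac\mu2\Phi V'\eta^2,\notag\\
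F\,c\eta&\simeq c\big(\eta_x^2-\eta_t^2+(1+V)\eta^2\big)+c'\eta X\eta,\label{eq:equi}
\end{align}
and $\Phi''\eta X\eta\simeq-\frac\mu2\Phi'''\eta^2$. Therefore, if $\Phi'>0$,
\begin{equation}\label{eq:square}
F\Big(\Phi X\eta+\frac\mu2\Phi'\eta\Big)\simeq\Phi'\Big(X\eta+\frac{\mu\Phi''}{2\Phi'}\eta\Big)^2+\Big(\frac{\mu^2}4\Phi'(\log\Phi')''-\frac\mu2\Phi V'\Big)\eta^2.
\end{equation}

Let $\varrho>0$ be smooth and even, with $\varrho=2-y^2$ for $|y|\le1$ and $\varrho=|y|$ for $|y|\ge2$. Take $\Phi$ odd with $\Phi'=(1+\varrho/D)^{-2}$, where $D$ is a large constant. Then
\[
(\log\Phi')''=\frac{2(\varrho')^2}{(D+\varrho)^2}-\frac{2\varrho''}{D+\varrho}.
\]
This is positive for $|y|\le1$ and equal to $2(D+|y|)^{-2}$ for $|y|\ge2$. For $1\le|y|\le2$ it is $O(D^{-1})$, while $-\Phi V'$ has there a positive lower bound independent of $D$. Also $-\Phi V'\ge0$ everywhere. Fixing $D$ large, the coefficient of $\eta^2$ in the last term of \eqref{eq:square} is $\gtrsim\jp y^{-4}$.

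Since $\Phi'\asymp\jp y^{-2}$ and $|\Phi''|\lesssim\jp y^{-3}$, the integral of $\jp y^{-2}(X\eta)^2+\jp y^{-4}\eta^2$ is thus bounded by the right-hand side of \eqref{eq:vir}. We conclude using \eqref{eq:equi} with $c=\jp y^{-4}$ and the inequality $\frac12\eta_t^2\le\eta_t^2-\eta_x^2+2(X\eta)^2$.
\end{proof}

\begin{lemma}\label{le:ener}
Let $z$ be admissible on $I$, $t_0\in I$ and $k\in\{1,2\}$. Then
\[
\sup_I\|\vec\eta\|_{\HH^k}+\Big(\int_I\|\vec\eta\|_\loc^2\Big)^{\frac12}\lesssim\|\vec\eta(t_0)\|_{\HH^k}+\|\jp y^2F\|_{L^2(I,H^{k-1})}+\|\vec G\|_{L^1(I,\HH^k)}.
\]
\end{lemma}

\begin{proof}
When $\vec G=0$,
\begin{equation}\label{eq:ener}
\frac{\ud}{\ud t}\int\Big\{\frac12\big(\eta_t^2+\eta_x^2+(1+V)\eta^2\big)+\dot z\eta_t\eta_x\Big\}=\ddot z\int\eta_t\eta_x+\int F(\eta_t+\dot z\eta_x).
\end{equation}
At each time, the terms containing $F$ in \eqref{eq:vir} and \eqref{eq:ener} are $\lesssim\|\jp y^2F\|_{L^2}\|\vec\eta\|_\loc$. The case $k=1$ follows from Gronwall's lemma and Young's inequality, and $\vec G$ is included by Duhamel's formula. For $k=2$, differentiate \eqref{eq:lin} in $x$ and put $-V'\eta_1$ into $F$.
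\end{proof}

For homogeneous solutions, $|\frac{\ud}{\ud t}\|\vec\eta\|_\loc^2|\lesssim\|\vec\eta\|_\loc^2$, and thus
\begin{equation}\label{eq:point}
\|\vec\eta(t)\|_\loc^2\lesssim\int_t^{t+1}\|\vec\eta\|_\loc^2.
\end{equation}

\subsection{Estimates on hyperboloids}
In the cone $|x|<t$, set
\[
t=\tau\cosh\theta,\quad x=\tau\sinh\theta,\quad \eta=\tau^{-1/2}\phi(\tau,\theta).
\]
Then $\partial_\theta=t\partial_x+x\partial_t$ and $\ud x\ud t=\tau\ud\theta\ud\tau$. A homogeneous solution satisfies
\begin{equation}\label{eq:phi}
\phi_{\tau\tau}+m\phi+B\phi=0,\qquad m=1+\frac1{4\tau^2},\quad B=-\frac1{\tau^2}\partial_\theta^2+V(y)\ge0.
\end{equation}
With norms and scalar products in $L^2(\mathrm d\theta)$, define
\[
\mathcal E(\tau)=\|\phi_\tau\|^2+m\|\phi\|^2+\langle B\phi,\phi\rangle,\qquad
\mathcal K(\tau)=\langle B\phi_\tau,\phi_\tau\rangle+m\langle B\phi,\phi\rangle+\|B\phi\|^2.
\]
The quantity $\mathcal K$ measures how far the velocity of the wave is from $x/t$. The next result bounds it, as well as the local energy, in terms of the acceleration of the potential.

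\begin{proposition}\label{pr:hyp}
Let $T\ge10$ and $T^{-1/2}\le\xi_0\le1$. Let $z$ be admissible on $[T,\infty)$, with $|z(T)|\le T/4$ and $|\dot z(T)-z(T)/T|\le\xi_0$. Let $\eta$ be a homogeneous solution such that $\vec\eta(T)$ is supported in $|x|\le T/2$ and
\begin{equation}\label{eq:hyp0}
\|\vec\eta(T)\|_{\HH^2}\lesssim1,\qquad \int_T^{20T}\mathcal K\ud\tau\lesssim\xi_0^2T.
\end{equation}
Set
\[
\xi(t)=\xi_0\Big(\frac Tt\Big)^{\frac12}+\int_T^\infty\min\Big(\frac st,\frac ts\Big)^{\frac12}|\ddot z(s)|\ud s.
\]
Then, for all $s\ge20T$,
\begin{equation}\label{eq:hyp1}
\mathcal E(s)\lesssim1,\qquad \mathcal K(s)\lesssim\xi(s)^2,\qquad \int_s^{4s}\|\vec\eta\|_\loc^2\ud t\lesssim\xi(s),
\end{equation}
and for all $t\ge800T$,
\begin{equation}\label{eq:hyp2}
\|\eta(t)\|_{L^\infty}^2+\|\vec\eta(t)\|_\loc^2+\int_t^\infty\|\vec\eta\|_\loc^2\lesssim\xi_0\Big(\frac Tt\Big)^{\frac14}+\int_T^\infty|\ddot z|.
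\end{equation}
If $\xi_0=1$, the second assumption in \eqref{eq:hyp0} follows from the first one.
\end{proposition}

\begin{proof}
On the support of $\eta$ we have $t-|x|\ge T/2$, and so $\tau^2\ge Tt/2$. In particular, $t\asymp\tau\asymp T$ on the part of the support where $T\le\tau\le20T$. By Lemma~\ref{le:ener} with $k=2$, we get $\int_T^{20T}(\mathcal E+\mathcal K)\lesssim T$. This proves the last assertion. For any $\xi_0$, it also allows us to fix $\tau_0\in[10T,20T]$ with $\mathcal E(\tau_0)\lesssim1$ and $\mathcal K(\tau_0)\lesssim\xi_0^2$.

Since $(t\dot z-z)'=t\ddot z$, the function $\xi$ satisfies
\begin{equation}\label{eq:xi}
\begin{gathered}
t^{-\frac12}\le\xi(t)\lesssim1,\qquad \xi(s)\le\max\Big(\frac st,\frac ts\Big)^{\frac12}\xi(t),\\
\Big|\dot z(t)-\frac{z(t)}t\Big|\le\xi(t),\qquad \int_{\max(T,t/2)}^{5t}|\ddot z|\lesssim\xi(t).
\end{gathered}
\end{equation}
Let $\Lambda(s)=\int_s^{4s}\|\vec\eta\|_\loc^2$. By Lemma~\ref{le:ener}, $\Lambda\lesssim1$.

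\emph{Step 1. Variation of $\mathcal K$.} We have
\[
\partial_\tau B=-\frac2\tau B+U,\qquad U=\frac1\tau\big(2V(y)+(x-t\dot z)V'(y)\big).
\]
Since $m$ is decreasing and $B\ge0$, equation \eqref{eq:phi} gives $\mathcal E'\le\langle U\phi,\phi\rangle$ and
\[
\tau^{-2}(\tau^2\mathcal K)'\le\langle U\phi_\tau,\phi_\tau\rangle+m\langle U\phi,\phi\rangle+2\langle U\phi,B\phi\rangle.
\]
After one integration by parts in $\theta$, the last term contains only first derivatives of $\phi$. From $x-t\dot z=y-(t\dot z-z)$ and \eqref{eq:xi},
\[
|U|+\tau^{-1}|\partial_\theta U|\lesssim(t/\tau)^2\big(\xi(t)+|\ddot z(t)|\big)e^{-|y|}.
\]
We integrate in $\tau$ and return to the variables $(t,x)$. Where $|x|\le t/2$, we have $\tau\le t\le\frac65\tau$. Where $|x|\ge t/2$, we have $|y|\ge t/4$, and the contribution is exponentially small. Using \eqref{eq:point} for the term containing $\ddot z$, we obtain $\mathcal E\lesssim1$ on $[\tau_0,\infty)$ and
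\begin{equation}\label{eq:dK}
\tau^2\mathcal K(\tau)-s^2\mathcal K(s)\lesssim s^2\xi(s)\big(\Lambda(s)+\xi(s)\big)\quad\mbox{for $\tau_0\le s\le\tau\le2s$.}
\end{equation}
In particular, $\mathcal K$ is bounded. In the next two steps we replace $\xi$ by $\xi+\epsilon$, $0<\epsilon<1$. This preserves \eqref{eq:xi} and \eqref{eq:dK}, and ensures that
\[
M:=1+\sup_{\tau\ge\tau_0}\mathcal K(\tau)^{1/2}/\xi(\tau)<\infty.
\]

\emph{Step 2. Bound on the local energy.} We claim that for $s\ge\tau_0$,
\begin{equation}\label{eq:Lambda}
\Lambda(s)\lesssim\lambda,\quad\mbox{where }\lambda:=M\xi(s).
\end{equation}
We may assume $\lambda\le\frac1{16}$. Let $R=\lambda s$, so that $R^2\ge s$ and $R^{-1}\le\lambda$. Set
\[
\tilde\eta=\chi_1(t/s)\chi_2(y/R)\eta,
\]
where the smooth cut-offs $\chi_1$, $\chi_2$ are equal to $1$ on $[1,4]$, $[-1,1]$ and supported in $[\frac12,5]$, $[-2,2]$ respectively. On the support $\mathcal D$ of their product, $|x|\le t/2$ and
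\[
X\eta=t^{-1}\partial_\theta\eta+(\dot z-x/t)\eta_t,\qquad|\dot z-x/t|\lesssim\lambda.
\]
By the definition of $M$, and by \eqref{eq:hyp0} for $\tau\le\tau_0$,
\[
\|X\eta\|_{L^2(\mathcal D)}^2\lesssim\int_{s/3}^{5s}\mathcal K\ud\tau+\lambda^2s\lesssim\lambda^2s.
\]
The same bound holds for $X\tilde\eta$. Now, $\tilde\eta$ solves \eqref{eq:lin} with $\vec G=0$ and
\[
F=\frac2s\chi_1'\chi_2\eta_t-\frac2R\chi_1\chi_2'X\eta+O(R^{-2})\eta+O\Big(\frac{|\ddot z|}R\Big)\eta,
\]
all terms being supported in $\mathcal D$. The first three terms are $O(s^{-1/2})$ in $L^2(\mathcal D)$. The last one is $O(R^{-1})$ in $L^1_tL^2_x$. Since $\|\jp y^{-2}\eta\|_{L^2(\mathcal D)}\lesssim1$, Lemma~\ref{le:vir} yields
\[
\int\|(\tilde\eta,\tilde\eta_t)\|_\loc^2\ud t\lesssim\xi(s)+s^{-\frac12}\big(\lambda s^{\frac12}+1\big)+R^{-1}\lesssim\lambda.
\]
The region $|y|\ge R$ contributes $O(sR^{-4})=O(\lambda)$ to $\Lambda(s)$. This proves \eqref{eq:Lambda}.

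\emph{Step 3. Conclusion.} We sum \eqref{eq:dK} over $s=2^j\tau_0\le\tau$, using \eqref{eq:Lambda} and $s\xi(s)^2\le\tau\xi(\tau)^2$. This gives
\[
\tau^2\mathcal K(\tau)\lesssim T^2\xi_0^2+M\tau^2\xi(\tau)^2\lesssim M\tau^2\xi(\tau)^2.
\]
Thus $M^2\lesssim M$, and \eqref{eq:hyp1} follows by letting $\epsilon\to0$.

Next, for $\tau\ge 20T$,
\[
\eta^2=\tau^{-1}\phi^2\le2\|\phi\|\,\|\tau^{-1}\phi_\theta\|\lesssim\xi(\tau).
\]
Since $\tau^2\ge Tt/2$ on the support, the $L^\infty$ bound in \eqref{eq:hyp2} follows. The other two bounds follow from \eqref{eq:hyp1} by dyadic summation and from \eqref{eq:point}.
\end{proof}

\subsection{Confinement by a slowly accelerating potential}
From now on, $T=T_{n_0}$. Fix $\chi\in C_c^\infty((1,2))$ with $\|\chi\|_{L^2}=1$, and define the initial shape of the cloud by
\[
g=(\theta_0\tau)^{-\frac12}\chi(\theta/\theta_0)\cos\tau,\qquad\theta_0=n_0^{-5/2},
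\]
extended by $0$ outside the cone. Then $\|\vec g(T)\|_{\HH^1}=1+o(1)$, and $\|\vec g(T)\|_{\HH^k}\lesssim1$ for each $k$.

\begin{proposition}\label{pr:cloud}
Let $z$ be admissible on $[T,\infty)$ and such that
\begin{equation}\label{eq:z0}
|z(T)|\le1,\qquad|\dot z(T)|\le n_0^{-3},\qquad\int_{J_n}|\ddot z|\lesssim n^{-3}\quad\mbox{for all $n\ge n_0$.}
\end{equation}
Let $\zeta$ be the homogeneous solution with $\vec\zeta(T)=\vec g(T)$. The following hold for $n_0$ large.
\begin{enumerate}
\item $\|\vec\zeta\|_{1,(n_0)}\lesssim n_0^{-3/2}$.
\item Assume in addition that $v_\infty-\dot z(t)\asymp1/\log t$ on $[T,\infty)$, for some $v_\infty$. Then, for all large $t$,
\[
\|\vec\zeta(t)\|_{\HH^1}=1+o(1),\qquad\|\vec\zeta(t)\|_{\HH^1(|y|\ge Ct/\log t)}=o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Proof of (i). For $t\in[T,10^4T]$, we have $|z|\lesssim n_0^{-3}T$, so that $y\gtrsim\theta_0T$ on the support of $g$. By \eqref{eq:phi}, $\|(\Box+1+V)g\|_{H^1}\lesssim(\theta_0T)^{-2}$ for such $t$. Lemma~\ref{le:ener} gives
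\begin{equation}\label{eq:zg}
\sup_{[T,10^4T]}\|\vec\zeta-\vec g\|_{\HH^2}^2+\int_T^{10^4T}\|\vec\zeta\|_\loc^2\lesssim T^{-1}.
\end{equation}
Consequently, \eqref{eq:hyp0} holds for $\zeta$ with $\xi_0=n_0^{-3}$. To prove (i), we may take $z$ affine after $T_{n_0+1}$. We then use \eqref{eq:zg} up to time $10^4T$ and \eqref{eq:hyp2} afterwards.

Proof of (ii). We apply Proposition~\ref{pr:hyp} to $\zeta=\tau^{-1/2}\phi$, with $\xi_0=n_0^{-3}$. From \eqref{eq:z0} and $T_{n+1}/T_n=e^{2n+1}$,
\[
\sup_{J_n}\xi+\int_{J_n}\xi\frac{\ud\tau}\tau\lesssim n^{-3}.
\]
Since $\log\tau\asymp n^2$ on $J_n$, it follows that
\begin{equation}\label{eq:sum}
\sup_{\tau\ge T}\xi\log\tau+\int_T^\infty\big(\xi+\xi^2\log^2\tau\big)\frac{\ud\tau}\tau\lesssim\frac1{n_0}.
\end{equation}
By \eqref{eq:ener}, \eqref{eq:hyp2} and $\int|\ddot z|\lesssim n_0^{-2}$, we have $\|\vec\zeta(t)\|_{\HH^1}=1+o(1)$ for $t\ge800T$.

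\emph{Step 1. An almost monotone quantity.} Write $v_\infty=\tanh\theta_\infty$. The assumptions imply
\[
\theta_\infty\asymp n_0^{-2},\qquad v_\infty t-z(t)\asymp t/\log t\quad\mbox{for $t\ge T$.}
\]
Let $\kappa(\tau)=c_1/\log\tau$. We fix $c_1>0$ so small that $\kappa\le\theta_\infty/2$, and that $y\gtrsim t/\log t$ wherever $\theta\ge\theta_\infty-\kappa$. Set
\[
\Xi_0=\Theta\Big(\frac{\theta_\infty-\theta}{\kappa(\tau)}\Big),\qquad\Xi=\Theta(y)\Xi_0,\qquad\omega=\partial_\theta\Xi_0.
\]
The weight $\Xi$ is supported in $z(t)\le x\le v_\infty t$, and $\Theta(y)=1$ on the support of $\omega$. Since $\kappa$ decreases, $\partial_\tau\Xi_0\ge0$. Moreover,
\[
|\partial_\theta^j\omega|\lesssim\kappa^{-j-1},\qquad|\partial_\tau\partial_\theta^j\omega|\lesssim\tau^{-1}\kappa^{-j}.
\]

The density $\mathsf e=\frac12(\phi_\tau^2+\tau^{-2}\phi_\theta^2+m\phi^2)$ satisfies
\[
\partial_\tau\mathsf e=\tau^{-2}\partial_\theta(\phi_\tau\phi_\theta)-\tau^{-3}\phi_\theta^2+\tfrac12m'\phi^2-V\phi\phi_\tau.
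\]
Using \eqref{eq:hyp1} and the sign of $\partial_\tau\Xi_0$, we get for $\tau\ge20T$
\begin{equation}\label{eq:mono}
\frac{\ud}{\ud\tau}\int\Xi\mathsf e\ud\theta\ge-\frac1{\tau^2}\int\omega\phi_\tau\phi_\theta\ud\theta-C\frac{\xi^2}\tau-C\int_{|x|\le t/2}e^{-|y|}\mathsf e\ud\theta.
\end{equation}
To cancel the first term on the right, let
\[
\mathcal I=\frac1\tau\int\phi_\tau\Big(\omega\phi_\theta+\frac12\omega_\theta\phi\Big)\ud\theta,\qquad|\mathcal I|\lesssim\xi\log\tau+\frac{\log^2\tau}\tau.
\]
By \eqref{eq:phi},
\begin{align*}
\mathcal I'&=-\frac{\mathcal I}\tau-\frac1{\tau^3}\int\Big(\omega_\theta\phi_\theta^2-\frac14\omega_{\theta\theta\theta}\phi^2\Big)\\
&\quad+\frac1\tau\int\phi_\tau\Big(\omega_\tau\phi_\theta+\frac12\omega_{\theta\tau}\phi\Big)-\frac1\tau\int V\phi\Big(\omega\phi_\theta+\frac12\omega_\theta\phi\Big).
\end{align*}
As $V$ is $O(\tau^{-10})$ on the support of $\omega$, this gives
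\[
\mathcal I'=-\frac1{\tau^2}\int\omega\phi_\tau\phi_\theta\ud\theta+O\Big(\frac{\xi^2\log^2\tau+\xi}\tau\Big).
\]
We subtract this from \eqref{eq:mono} and integrate. The last term of \eqref{eq:mono} contributes at most $C\int_{20T}^\infty\|\vec\zeta\|_\loc^2\lesssim\int_T^\infty\xi\ud\tau/\tau$. By \eqref{eq:sum}, all the errors are $o(1)$.

By \eqref{eq:zg} and $n_0^{-3}\ll\theta_0\ll n_0^{-2}$, there is $\tau\in[20T,40T]$ with $\int\Xi\mathsf e\ud\theta=\frac12+o(1)$. We conclude that
\begin{equation}\label{eq:trap}
\int\Xi\mathsf e\ud\theta\ge\frac12-o(1)\quad\mbox{for all $\tau\ge40T$.}
\end{equation}

\emph{Step 2. Return to fixed times.} Let $t_1$ be large, $s=t_1/\cosh\theta_\infty$ and $h=s/\log s$. Consider
\[
\mathcal D=\{s\le\tau\le s+h\}\cap\{z(t)\le x\le v_\infty t\}.
\]
On $\mathcal D$, we have $\theta=o(1)$ and $|\theta-\theta_\infty|\lesssim1/\log s$. Hence the values of $t$ on $\mathcal D$ form an interval of length $(1+o(1))h$ containing $t_1$. By \eqref{eq:trap},
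\[
\iint_{\mathcal D}(\zeta_t^2+\zeta_x^2+\zeta^2)\ud x\ud t\ge(1-o(1))h.
\]
So there is $t_2$ with $|t_2-t_1|\le2h$ such that the $\HH^1$ norm of $\vec\zeta(t_2)$ is $1+o(1)$ on $[z(t_2),v_\infty t_2]$. It is then $o(1)$ outside this interval. We split $\vec\zeta(t_2)$ by a cut-off equal to $1$ on the interval. Finite speed of propagation for the main piece, and Lemma~\ref{le:ener} for the other one, give (ii) at time $t_1$.
\end{proof}

\subsection{A weak Strichartz estimate}
Since the cloud does not scatter, the usual global Strichartz estimates are not available. The following substitute will suffice.

\begin{lemma}\label{le:str}
Let $z$ be admissible on $I$, and let $\partial_t\vec r=(r_2,\partial_x^2r_1-r_1+F)+\vec G$ on $I$, with
\[
\sup_I\|\vec r\|_{\HH^1}+\|\jp y^2F\|_{L^2(I,L^2)}+\|\vec G\|_{L^1(I,\HH^1)}\lesssim1.
\]
Then $|\{t\in I:\|r_1(t)\|_{L^\infty}>\lambda\}|\lesssim\lambda^{-6}$ for $0<\lambda\le1$.
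\end{lemma}

\begin{proof}
We may assume that $\lambda$ is small. Let $\mathcal U(t)=e^{-it\jp{\partial_x}}$, where $\jp{\partial_x}=(1-\partial_x^2)^{1/2}$. The function $\jp{\partial_x}r_1+ir_2$ is given by Duhamel's formula for $\mathcal U$, with the source $iF$ and a source bounded in $L^1(I,L^2)$.

Split $I$ into $O(\lambda^{-2})$ intervals $J$ such that
\[
\int_J|\ddot z|+\|\jp y^2F\|_{L^2(J,L^2)}^2\le\lambda^2.
\]
Fix such a $J$, and $k_J$ such that $k_J/\jp{k_J}$ is a value of $\dot z$ on $J$. Let $C_1$ be a large constant. By the Cauchy-Schwarz inequality, the frequencies $|k-k_J|\lesssim C_1\lambda^2$ contribute $O(\lambda)$ to $\|r_1(t)\|_{L^\infty}$. We decompose the other frequencies with smooth multipliers $\Pi_\mu$ localizing to $|k-k_J|\asymp\mu$, for dyadic $\mu\ge C_1\lambda^2$.

Set $\bar\mu=\min(\mu,1)$. For such $k$ and for $t\neq s$ in $J$,
\[
\Big|\frac{z(t)-z(s)}{t-s}-\frac k{\jp k}\Big|\gtrsim\bar\mu.
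\]
After two integrations by parts in $k$, the kernel of $\mathcal U(t-s)\Pi_\mu^2$ at the point $z(t)-z(s)$ is therefore $O\big(\mu(1+\mu\bar\mu|t-s|)^{-2}\big)$. Schur's test, and then Minkowski's inequality in $y$, give
\[
\Big\|\int_J\mathcal U(-s)\Pi_\mu F(s)\ud s\Big\|_{L^2}\lesssim\bar\mu^{-\frac12}\|\jp y^2F\|_{L^2(J,L^2)}.
\]

The dispersive estimate $\|\mathcal U(t)\Pi_\mu^2\|_{L^1\to L^\infty}\lesssim\jp\mu^{3/2}|t|^{-1/2}$ implies the standard bound
\begin{equation}\label{eq:Str}
\|\jp{\partial_x}^{-1}\mathcal U(t)\Pi_\mu\varphi\|_{L^4_tL^\infty_x}\lesssim\jp\mu^{-\frac14}\|\varphi\|_{L^2}.
\end{equation}
By the Christ-Kiselev lemma \cite{CK}, an integral operator bounded from $L^2_t$ to $L^4_t$, with values in Banach spaces, remains bounded when restricted to $s<t$. So the Duhamel term of $F$ contributes to $r_1$, in $L^4(J,L^\infty)$, at most
\[
C\lambda\sum_{\mu\ge C_1\lambda^2}\bar\mu^{-\frac12}\jp\mu^{-\frac14}\lesssim1.
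\]
The contributions of the initial data on $J$ and of $\vec G$ are also $O(1)$, by \eqref{eq:Str}. Thus $|\{t\in J:\|r_1(t)\|_{L^\infty}>C\lambda\}|\lesssim\lambda^{-4}$, and we sum over $J$.
\end{proof}

\section{Dynamics close to a solitary wave}\label{S:3}

\subsection{Decomposition close to a soliton}
Let $\Omega(\vec r,\vec s)=\int(r_1s_2-r_2s_1)$, and set $\vec Z_1=\vec Q_v'$, $\vec Z_2=\partial_v\vec Q_v$. At $v=0$, we have $\vec Z_1=(Q',0)$ and $\vec Z_2=(0,-Q')$, so that $\Omega(\vec Z_2,\vec Z_1)=\|Q'\|_{L^2}^2$.

Let $\vec u$ be an $\HH^4$ solution of \eqref{nlkg} which stays close in $\HH^3$ to the translates of $(Q,0)$. By the implicit function theorem, there are unique $C^1$ functions $z$ and $v$, with $v$ and $\vec r$ small, such that
\begin{equation}\label{eq:dec}
\vec u=\vec Q_v(y)+\vec r,\qquad\Omega(\vec r,\vec Z_1)=\Omega(\vec r,\vec Z_2)=0.
\end{equation}
The equation of $\vec r$ is
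\begin{equation}\label{eq:r}
\partial_t\vec r=\big(r_2,\ \partial_x^2r_1-r_1+f'(Q_v)r_1\big)+\vec G_1,
\end{equation}
where
\[
\vec G_1=(\dot z-v)\vec Z_1-\dot v\vec Z_2+(0,N),\qquad N=f(Q_v+r_1)-f(Q_v)-f'(Q_v)r_1.
\]
We set
\[
\NN=\|\sech(y/4)\,\vec r\,\|_{\HH^3},\qquad a^\pm=\langle\nu r_1\pm r_2,Y\rangle.
\]

\begin{lemma}\label{le:mod}
In this setting, $z$ is $C^2$ and
\begin{gather}
|\dot z-v|+|\dot v|+|\ddot z|\lesssim\NN^2,\label{eq:mod}\\
\Big|\|Q'\|_{L^2}^2\dot v+\frac12\int f''(Q)Q'r_1^2\Big|\lesssim\big(|v|+\NN+\|r_1\|_{L^\infty}\big)\NN^2,\label{eq:force}\\
|\dot a^\pm\mp\nu a^\pm|\lesssim(|v|+\NN)\NN,\qquad\|P\vec r\|_{\HH^4}\lesssim|a^+|+|a^-|+|v|\NN,\label{eq:a}\\
\|\vec G_1\|_{\HH^4}\lesssim\NN^2+\|r_1\|_{L^\infty}^{p-1}.\label{eq:G}
\end{gather}
\end{lemma}

\begin{proof}
The linear operator $\mathcal A$ on the right of \eqref{eq:r} is antisymmetric for $\Omega$. It satisfies $(\mathcal A+v\partial_y)\vec Z_1=0$ and $(\mathcal A+v\partial_y)\vec Z_2=-\vec Z_1$. Differentiating the orthogonality relations, we thus find
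\[
\Omega(\vec G_1,\vec Z_j)+\Omega\big(\vec r,\dot v\,\partial_v\vec Z_j-(\dot z-v)\vec Z_j'\big)=0,\quad j=1,2.
\]
This is a linear system for $(\dot z-v,\dot v)$, with right-hand side $(\langle N,Q_v'\rangle,\langle N,\partial_vQ_v\rangle)$. Its matrix is a fixed invertible one plus $O(|v|+\NN)$. Since $|N|\lesssim r_1^2$, we obtain the bounds on $\dot z-v$ and $\dot v$. Taylor's formula gives \eqref{eq:force}.

The time derivative of the matrix is bounded, and $|\partial_tN|\lesssim r_1^2+|r_1\partial_tr_1|$. Hence $|\ddot z-\dot v|\lesssim\NN^2$, which completes \eqref{eq:mod}. The estimates \eqref{eq:a} follow from \eqref{eq:r}, from $\LL Y=-\nu^2Y$, and from $|\langle r_j,Q'\rangle|\lesssim|v|\NN$, a consequence of \eqref{eq:dec}.

Last,
\[
N=f(r_1)+Q_vr_1^2\int_0^1\!\!\int_0^1(1-s)f'''(\sigma Q_v+sr_1)\ud\sigma\ud s.
\]
The second term is $O(\NN^2)$ in $H^3$. By the Gagliardo-Nirenberg inequalities, $\|f(r_1)\|_{H^3}\lesssim\|r_1\|_{L^\infty}^{p-1}\|r_1\|_{H^3}$. This proves \eqref{eq:G}.
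\end{proof}

\subsection{Reflection of the incident wave}
Define
\[
A_0(s)=\frac1{\sqrt s\log s},\quad A(s)=\Theta\Big(\frac sT-2\Big)A_0(s),\quad w(t,x)=A(t-\sqrt2x)e^{i(x-\sqrt2t)},
\]
with $A(s)=0$ for all $s\le2T$. Then
\begin{equation}\label{eq:w}
(\Box+1)w=-A''(t-\sqrt2x)e^{i(x-\sqrt2t)},\qquad\int_{J_n}A_0^2=\frac1{n^2}-\frac1{(n+1)^2}.
\end{equation}

\begin{lemma}\label{le:app}
Let $z$ be $C^2$ on $[T,T_*]$, with $|z(T)|\le1$ and $|\dot z|+|\ddot z|\le\beta$, where $T^{-1/2}\le\beta\le\frac14$. Let $b(t)=w(t,z(t))$. Then
\begin{equation}\label{eq:b}
|b|\lesssim A_0,\qquad|\dot b+i\sqrt2b|+|\ddot b+2b|\lesssim\beta A_0.
\end{equation}
Moreover, there is a real function $w_\app$, depending at time $t$ only on $z|_{[T,t]}$, such that $\vec w_\app(T)=\re\vec w(T)$ and the following hold.
\begin{enumerate}
\item \emph{Local behavior.} For $j\le4$,
\[
\big|\partial_x^j\big(\vec w_\app-\re(b\Psi,-i\sqrt2b\Psi)\big)\big|\lesssim\beta A_0(t)\jp y^2.
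\]
\item \emph{Equation.} $(\Box+1-f'(Q(y)))w_\app=F_0+G_0$, where
\[
\|\jp y^2F_0\|_{H^3}\lesssim\beta A_0(t),\qquad\|G_0\|_{H^3}\lesssim t^{-2}.
\]
\item \emph{Global bounds.}
\[
\|\vec w_\app\|_{\HH^4}\lesssim\frac1{n_0},\quad\|w_\app\|_{L^\infty}\lesssim\frac1{\log t},\quad\|\vec w_\app-\re\vec w\|_{\HH^3(|x|\ge2t)}\lesssim\frac1t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The estimates \eqref{eq:b} are immediate. The function $b$ vanishes near $t=T$. For $t\le T$, we set $b=0$ and $z=z(T)$.

Let $\chi_-=1-\Theta$. Choose $h$ such that $\hat h(k)=\int he^{-iky}\ud y$ is smooth and supported in $\frac12\le|k|\le2$, with $\frac i2\hat h(1)=c_{\rm t}$ and $\frac i2\hat h(-1)=c_{\rm r}$. Set
\[
\mathcal G(s,\cdot)=\frac{\sin(s\jp{\partial_x})}{\jp{\partial_x}}h,\qquad\Gamma=\int_0^\infty e^{i\sqrt2s}\mathcal G(s,\cdot)\ud s=\frac i2e^{i|\cdot|}*h.
\]
Then $(-\partial_y^2-1)\Gamma=h$, and $\psi:=\Psi-\chi_-e^{iy}-\Gamma$ is a Schwartz function. We define
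\begin{gather*}
w_{\rm out}(t,x)=\int_T^tb(s)\,\mathcal G(t-s,x-z(s))\ud s,\\
w_\app=\re\big[\chi_-(y)w+b\psi(y)+w_{\rm out}\big].
\end{gather*}

Proof of (i). On the support of $\hat h$, the group velocity is at least $5^{-1/2}>\frac13$ in absolute value. Hence $\mathcal G$ and its derivatives are bounded, and they decay rapidly in $s$ for $|x|\le s/3$. In particular, they are $O(\min(1,\jp y^4s^{-4}))$ at the points $(s,x)$ with $|x-y|\le s/4$. Next,
\[
|z(t)-z(t-s)|\le\beta s,\qquad|b(t-s)-e^{i\sqrt2s}b(t)|\lesssim\beta sA_0(t).
\]
The second bound follows from \eqref{eq:b} for $s\le t/2$, and from $|b|\lesssim\beta$ and $sA_0(t)\ge1$ for $s\ge t/2$. Therefore,
\[
|w_{\rm out}-b\Gamma(y)|\lesssim\beta A_0(t)\int_0^\infty s\min(1,\jp y^4s^{-4})\ud s\lesssim\beta A_0(t)\jp y^2.
\]
Derivatives are estimated in the same way, using $\int_0^\infty e^{i\sqrt2s}\partial_s\mathcal G\ud s=-i\sqrt2\Gamma$ for the time derivative. Finally, $|w-be^{iy}|\lesssim t^{-1}A_0(t)\jp y$ for $y\le1$, and similarly for derivatives. This proves (i).

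Proof of (ii). Let $G_0=\chi_-\re(\Box+1)w$, which is estimated by \eqref{eq:w}. We have $(\Box+1)w_{\rm out}=bh(y)$. By \eqref{eq:b}, up to terms of size $\beta A_0$ which decay rapidly in $y$,
\[
(\Box+1)w_\app-G_0=\re\big[b(-\partial_y^2-1)(\chi_-e^{iy}+\psi+\Gamma)\big]=f'(Q)\re(b\Psi).
\]
We conclude by (i).

Proof of (iii). By the same non-stationary phase argument, the $H^k$ scalar product of $\mathcal U(\pm s)h(\cdot-z(s))$ and $\mathcal U(\pm s')h(\cdot-z(s'))$ is $O(\jp{s-s'}^{-2})$. So the contribution of any interval $J$ of values of $s$ to $\vec w_{\rm out}$ is $O(\|b\|_{L^2(J)})$ in $\HH^4$. This gives the first bound, and it gives the second one for $s\ge t/2$. For $s\le t/2$, the dispersive estimate yields $t^{-1/2}\int_T^{t}A_0\lesssim1/\log t$. The last bound follows from finite speed of propagation and the decay of $h$ and $\psi$.
\end{proof}

\section{Construction of a soliton carrying a cloud}\label{S:4}
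In this Section, we prove Theorem~\ref{th:1}. We fix $\delta$ small, and then $n_0$ large depending on $\delta$. The initial data are prescribed at time $T=T_{n_0}$, and a time translation then gives the statement. Let
\begin{equation}\label{eq:data}
\vec u(T)=(Q,0)+\re\vec w(T)+\delta\mathcal R\vec g(T)+\frac a{2\nu}(Y,\nu Y)+\vec\varphi.
\end{equation}
The number $a$, with $|a|\le2\delta n_0^{-3/2}$, is to be chosen. The function $\vec\varphi$ is arbitrary with $\|\jp x\vec\varphi\|_{\HH^4}\le T^{-1}$; the choice $\vec\varphi=0$ gives smooth data.

Since $P\mathcal R=0$ and $w(T)$ is supported in $x\le-T/\sqrt2$, the decomposition \eqref{eq:dec} satisfies
\begin{equation}\label{eq:init}
|z(T)|+|v(T)|+|a^+(T)-a|+|a^-(T)|\lesssim T^{-1},\qquad\NN(T)\lesssim\delta n_0^{-3/2}.
\end{equation}
Let
\[
\gamma(t)=\delta(\log t)^{-3/4},\quad\mbox{so that $\gamma\asymp\delta n^{-3/2}$ on $J_n$.}
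\]
We restrict $a$ to a closed interval on which $|a^+(T)|\le\gamma(T)$, and at the two ends of which $a^+(T)$ takes the values $\pm\gamma(T)$.

\subsection{Bootstrap estimates}
Set $\vec\e=\vec r-\vec w_\app$. Let $T_*$ be the supremum of the times up to which the decomposition exists and satisfies
\begin{gather}
\|\vec r\|_{\HH^3}+|v|\le\delta^{\frac12},\qquad\int_T^t\|\vec G_1\|_{\HH^4}\le1,\qquad\|\vec\e\|_{3,(n)}\le n^{-\frac32}\quad(n\ge n_0),\label{BS:1}\\
|a^+(t)|\le\gamma(t).\label{BS:2}
\end{gather}
Here and below, $J_n$ is intersected with $[T,T_*]$. To apply the results of Section~\ref{S:2}, we extend $z$ affinely after $T_*$.

\begin{proposition}\label{pr:boot}
On $[T,T_*]$, the curve $z$ satisfies \eqref{eq:z0}, and
\begin{equation}\label{eq:improved}
\|\vec r\|_{\HH^4}\lesssim\delta,\qquad|v|+\int_T^t\|\vec G_1\|_{\HH^4}=o(1),\qquad\|\vec\e\|_{3,(n)}\lesssim\delta n^{-\frac32}.
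\end{equation}
Moreover, with $\zeta$ as in Proposition~\ref{pr:cloud},
\begin{equation}\label{eq:rzeta}
\|\vec r-\delta\mathcal R\vec\zeta\|_{\HH^4}=o(1).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The trajectory and the nonlinear terms.} By \eqref{eq:mod} and \eqref{BS:1}, Lemma~\ref{le:app} applies with $\beta=\frac14$. It gives $\NN\lesssim A_0+\|\vec\e\|_{3,\loc}$ and
\begin{equation}\label{eq:N}
\sup_{J_n}\big(\NN^2+\|r_1\|_{L^\infty}^2\big)+\int_{J_n}\NN^2\lesssim n^{-3}.
\end{equation}
From \eqref{eq:mod} and \eqref{eq:init}, we deduce \eqref{eq:z0} and $|v|+|\dot z|+|\ddot z|\lesssim n_0^{-2}$. So we may take $\beta\asymp n_0^{-2}$ in Lemma~\ref{le:app}.

We apply Lemma~\ref{le:str} to \eqref{eq:r}, with $F=f'(Q_v)r_1$. By \eqref{eq:G}, \eqref{eq:N} and $p>8$,
\begin{equation}\label{eq:Gn}
\int_{J_n}\|\vec G_1\|_{\HH^4}\lesssim n^{-3}+\int_0^{Cn^{-3/2}}\lambda^{p-2}\lambda^{-6}\ud\lambda\lesssim n^{-3}+n^{-\frac32(p-7)}=o(1)\,n^{-\frac32}.
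\end{equation}
Summing in $n$ proves the second estimate in \eqref{eq:improved}.

\emph{Step 2. The discrete modes.} By \eqref{eq:a},
\begin{equation}\label{eq:a2}
\dot a^\pm=\pm\nu a^\pm+o(1)\NN.
\end{equation}
Integrating from $T$, we get $|a^-|\le\gamma$. Now multiply \eqref{eq:a2} by $a^\pm$ and integrate on $J_n$. Using \eqref{BS:2} and \eqref{eq:N}, we obtain $\int_{J_n}(a^\pm)^2\lesssim\delta^2n^{-3}$. Since $\Psi$ is orthogonal to $Y$ and $Q'$, Lemma~\ref{le:app} (i) gives $\|P\vec w_\app\|_{\HH^4}\lesssim\beta A_0$. By \eqref{eq:a}, it follows that
\begin{equation}\label{eq:P}
\sup_{J_n}\|P\vec\e\|_{\HH^4}^2+\int_{J_n}\|P\vec\e\|_{\HH^4}^2\lesssim\delta^2n^{-3}.
\end{equation}

\emph{Step 3. The transformed problem.} We have
\[
\partial_t\vec\e=(\e_2,-\LL\e_1+F_2)+\vec G_2,
\]
where
\[
F_2=(f'(Q_v)-f'(Q))r_1-F_0,\qquad\vec G_2=(G_{2,1},G_{2,2})=\vec G_1-(0,G_0).
\]
Let $S'$ and $S''$ be obtained by differentiating the coefficients of $S$ once and twice in $y$. These are first order operators with exponentially decaying coefficients. Set
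\[
\eta_1=S\e_1,\qquad\eta_2=S\e_2-\dot zS'\e_1.
\]
By \eqref{eq:S}, $\vec\eta$ solves \eqref{eq:lin} with
\[
F=SF_2-2\dot zS'\e_2+(\dot z^2S''-\ddot zS')\e_1,\qquad\vec G=S\vec G_2-(0,\dot zS'G_{2,1}).
\]
We have $\|\jp y^2F\|_{H^1}\lesssim n_0^{-2}(A_0+\|\vec\e\|_{3,\loc})$ and $\|\vec G\|_{\HH^2}\lesssim\|\vec G_1\|_{\HH^4}+t^{-2}$. Thus
\begin{equation}\label{eq:sources}
\|\jp y^2F\|_{L^2(J_n,H^1)}+\|\vec G\|_{L^1(J_n,\HH^2)}=o(1)\,n^{-\frac32}.
\end{equation}
Moreover, $\|\vec\eta(T)-\delta\vec g(T)\|_{\HH^2}\lesssim n_0^{-3}$, because $S\mathcal R=1$ and $SY=0$. From Lemma~\ref{le:ener} and Proposition~\ref{pr:cloud} (i), we obtain
\begin{equation}\label{eq:etazeta}
\sup_{[T,T_*]}\|\vec\eta-\delta\vec\zeta\|_{\HH^2}=o(1),\qquad\sup_{[T,T_*]}\|\vec\eta\|_{\HH^2}\lesssim\delta,\qquad\|\vec\eta\|_{1,(n_0)}\lesssim\delta n_0^{-\frac32}.
\end{equation}
The function $\vec\e$ is recovered by
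\begin{equation}\label{eq:inv}
\e_1=\mathcal R\eta_1+P\e_1,\qquad\e_2=\mathcal R(\eta_2+\dot zS'\e_1)+P\e_2.
\end{equation}
Together with \eqref{eq:P} and Lemma~\ref{le:app} (iii), this proves \eqref{eq:rzeta} and the first estimate in \eqref{eq:improved}.

\emph{Step 4. The exterior region.} We claim that
\begin{equation}\label{eq:ext}
\|\vec\eta(t_1)\|_{\HH^1(|x|\ge2t_1)}\lesssim t_1^{-1}\quad\mbox{for $t_1\in[T,T_*]$.}
\end{equation}
Consider $d=u-\re w$ in the region $\{T\le t\le t_1,\ |x|\ge t_1+t\}$, with norms taken on its time slices. By \eqref{eq:data} and the decay of the kernel of $\mathcal R$, $\|\vec d(T)\|_{\HH^3}\lesssim t_1^{-1}$. In this region, $|w|\lesssim t_1^{-1/2}$. By \eqref{eq:w}, as long as $\|d\|_{H^3}\le1$,
\[
\|(\Box+1)d\|_{H^2}\lesssim t_1^{-2}+\big(t_1^{-\frac12}+\|d\|_{H^3}\big)^{p-1}.
\]
The local energy inequality and a continuity argument give $\|\vec d(t_1)\|_{\HH^3}\lesssim t_1^{-1}$. Now \eqref{eq:ext} follows from Lemma~\ref{le:app} (iii).

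\emph{Step 5. Decay of the local norm.} Let $n>n_0$ with $T_n\le T_*$. By \eqref{eq:etazeta} and \eqref{eq:ext}, we can write $\vec\eta(T_{n-1})$ as the sum of a function supported in $|x|\le3T_{n-1}$, of size $O(\delta)$ in $\HH^2$, and of a function of size $O(T_{n-1}^{-1})$ in $\HH^1$.

Let $\vec\eta^{\,\flat}$ be the homogeneous solution whose data at $T_{n-1}$ is the first function. To estimate it on $J_n$, we may take $z$ affine after $T_{n+1}$, so that $\int_{T_{n-1}}^\infty|\ddot z|\lesssim n^{-3}$. After a time translation by $5T_{n-1}$, Proposition~\ref{pr:hyp} applies to $\delta^{-1}\eta^\flat$, with initial time $6T_{n-1}$ and $\xi_0=1$. By \eqref{eq:hyp2},
\[
\|\vec\eta^{\,\flat}\|_{1,(n)}^2\lesssim\delta^2\big((T_{n-1}/T_n)^{\frac14}+n^{-3}\big)\lesssim\delta^2n^{-3}.
\]
By Lemma~\ref{le:ener} on $J_{n-1}\cup J_n$ and \eqref{eq:sources}, we also have $\|\vec\eta-\vec\eta^{\,\flat}\|_{1,(n)}=o(1)n^{-3/2}$.

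In view of \eqref{eq:etazeta}, it holds $\|\vec\eta\|_{1,(n)}\lesssim\delta n^{-3/2}$ for all $n\ge n_0$. The last estimate in \eqref{eq:improved} follows from \eqref{eq:inv} and \eqref{eq:P}.
\end{proof}

\subsection{Choice of the unstable parameter}
For $\delta$ small, \eqref{eq:improved} strictly improves \eqref{BS:1}. Hence, if $T_*<\infty$, then $|a^+(T_*)|=\gamma(T_*)$. At any time of $[T,T_*]$ where $|a^+|=\gamma$, the estimates \eqref{eq:a2} and \eqref{eq:N} give
\[
\frac{\ud}{\ud t}\big((a^+)^2-\gamma^2\big)\ge2\nu\gamma^2-o(1)\gamma^2>0.
\]
Consider the two sets of values of $a$ for which $T_*<\infty$ and $a^+(T_*)=\gamma(T_*)$, respectively $a^+(T_*)=-\gamma(T_*)$. They are disjoint. By the above transversality and the continuity of the flow, they are relatively open, and each contains one endpoint of the interval of values of $a$. By connectedness, there is $a$ such that $T_*=\infty$. We fix such an $a$.

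\subsection{Acceleration of the soliton}
By \eqref{eq:mod} and \eqref{eq:N}, $v$ and $\dot z$ converge to the same limit $v_\infty$. By Lemma~\ref{le:app} (i) and \eqref{eq:improved},
\[
\int_{J_n}\big\|\sech(y/4)\big(r_1-\re(b\Psi)\big)\big\|_{L^2}^2\ud t\lesssim\delta^2n^{-3}.
\]
We have $(\re(b\Psi))^2=\frac12|b|^2|\Psi|^2+\frac12\re(b^2\Psi^2)$. From \eqref{eq:b}, $(b^2)'=-2i\sqrt2b^2+O(\beta A_0^2)$. Using also \eqref{eq:w}, we find
\[
\int_{J_n}b^2=o(1)\,n^{-3},\qquad\int_{J_n}|b|^2=(2+o(1))\,n^{-3}.
\]
Integrating \eqref{eq:force} on $J_n$ and using \eqref{eq:pressure}, we obtain
\[
v(T_{n+1})-v(T_n)=\Big(\frac{2|c_{\rm r}|^2}{\|Q'\|_{L^2}^2}+O(\delta)\Big)n^{-3}.
\]
We sum in $n$, and use $|\dot z-v(T_n)|\lesssim n^{-3}$ on $J_n$. For all $t\ge T$, this yields
\begin{equation}\label{eq:speed}
v_\infty-\dot z(t)=\Big(\frac{|c_{\rm r}|^2}{\|Q'\|_{L^2}^2}+O(\delta)\Big)\frac1{\log t}.
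\end{equation}
Since $c_{\rm r}\neq0$, we have proved (ii) of Theorem~\ref{th:1} for $\delta$ small. Taking $t=T$, we also get $v_\infty\asymp n_0^{-2}$, and so $v_\infty\in(0,\delta)$.

\subsection{End of the proof of Theorem~\ref{th:1}}
We have $\|\vec\rho-\vec r\|_{\HH^4}\lesssim|v-v_\infty|\lesssim1/\log t$, so it suffices to prove (i) and (iii) for $\vec r$. The $\HH^4$ bound is in \eqref{eq:improved}, and $\|r_1\|_{L^\infty}\to0$ by \eqref{eq:N}. Since $\partial_tr_2$ is bounded and $\partial_tr_1-r_2\to0$ uniformly, we also have $\|r_2\|_{L^\infty}\to0$. This proves (i).

By \eqref{eq:speed}, Proposition~\ref{pr:cloud} (ii) applies. The kernel of $\mathcal R$ decays exponentially. Hence, after doubling $C$, we have for large $t$
\[
\|\mathcal R\vec\zeta\|_{\HH^1(|y|\ge Ct/\log t)}=o(1).
\]
On the other hand, $\vec\zeta=S\mathcal R\vec\zeta$ and $\|\mathcal R\vec\zeta\|_{\HH^4}\lesssim\|\vec\zeta\|_{\HH^2}\lesssim1$. By interpolation,
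\[
1\lesssim\|\vec\zeta\|_{\HH^1}\lesssim\|\mathcal R\vec\zeta\|_{\HH^3}\lesssim\|\mathcal R\vec\zeta\|_{\HH^1}^{1/3}.
\]
Together with \eqref{eq:rzeta}, these two estimates give (iii) for $n_0$ large depending on $\delta$. \qed

\section{The case of stable kinks}\label{S:5}
In this Section, we prove Theorem~\ref{th:2}. Let $q\ge4$ be an integer, $p=2q+1>8$ and $H_\infty=H(\infty)$.

\emph{The potential.} The relation $W(H)=\frac12(H')^2$ defines a smooth, even and positive function on $(-H_\infty,H_\infty)$. Let $s=H_\infty-H(x)$. By \eqref{def:H}, for large $x$, both $H'$ and $s$ are equal to $2^{1/q}e^{-x}$ times an analytic function of $e^{-2qx}$ with value $1$ at $0$. It follows that $e^{-2qx}$ is an analytic function of $s^{2q}$, and that
\[
W(H_\infty-s)=\tfrac12s^2\,\mathcal F(s^{2q}),\qquad\mbox{$\mathcal F$ analytic,}\quad\mathcal F(0)=1.
\]
This formula extends $W$ across $\pm H_\infty$. Further away, we take any smooth, even and positive extension. Equation \eqref{eq:kink} has the form \eqref{nlkg} with $f(u)=u-W'(u)$. The function $f$ is smooth and vanishes at order at least $p$ at $\pm H_\infty$.

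\emph{The linearized operator.} We have $f'(H)=1-H'''/H'=(q+1)\sech^2(qy)$, that is, $\LL=S_2^*S_2$. So \eqref{eq:S} holds with the same operator $\LL_0$, with
\[
S=S_2,\qquad\mathcal R=S_2^*\LL_0^{-1},
\]
and with $P$ the projection onto $H'$. In particular, Section~\ref{S:2} applies as it stands. The new function $\Psi$ is a multiple of the image of the previous one by $S_1$. Thus $|c_{\rm r}|$ is unchanged, and \eqref{eq:pressure} and Lemma~\ref{le:app} hold with $H$ instead of $Q$.

\emph{The nonlinear term.} In Lemma~\ref{le:mod}, we write
\[
N=r_1^2\int_0^1(1-s)f''(H_v+sr_1)\ud s.
\]
For $\pm y\ge-1$, this equals $f(\pm H_\infty+r_1)$ plus $(H_v\mp H_\infty)r_1^2$ times a smooth function of $(H_v,r_1)$. The proof of \eqref{eq:G} then goes through, using a partition of unity.

\emph{The construction.} Sections~\ref{S:3} and~\ref{S:4} now apply with the following three changes.
\begin{itemize}
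\item The operator $S$ has order $1$, and $S'$, $S''$ have order $0$. All the Sobolev indices for $\vec r$, $\vec\e$, $\vec\varphi$, $\vec d$, $\NN$, $\vec G_1$ and $\mathcal R\vec\zeta$ are therefore lowered by one. Those for $\vec\eta$ and $\vec\zeta$ are the same.
\item In Step~4 of the proof of Proposition~\ref{pr:boot}, one takes $d=u\mp H_\infty-\re w$ for $\pm x>0$.
\item There is no eigenfunction $Y$. The parameter $a$, the functions $a^\pm$ and the estimate \eqref{BS:2} are absent, and \eqref{eq:P} follows from the orthogonality relations and Lemma~\ref{le:app} (i).
\end{itemize}
Proposition~\ref{pr:boot} thus gives $T_*=\infty$ for every $\vec\varphi$ with $\|\jp x\vec\varphi\|_{\HH^3}\le T^{-1}$. The last two subsections of Section~\ref{S:4} then yield (i)--(iii) for each of these solutions. \qed

\end{document}
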